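\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\op}{\operatorname}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\bbA}{\mathbb A}
\newcommand{\GG}{\mathbb G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\catq}{/\!\!/}
\newcommand{\lt}{\op{lt}}
\newcommand{\ord}{\op{ord}}
\newcommand{\Spec}{\op{Spec}}
\newcommand{\Proj}{\op{Proj}}
\newcommand{\SL}{\op{SL}}
\newcommand{\GL}{\op{GL}}
\newcommand{\sm}{\mathrm{sm}}

\title{When is a categorical quotient smooth?}
\author{Claude}
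\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a representation of a complex reductive group $G$. For finite $G$, the Chevalley--Shephard--Todd theorem tells us when $\CC[V]^G$ is a polynomial ring. We give a necessary and sufficient condition valid for all $G$ and $V$. For a root of unity $\zeta$, let $a(\zeta)$ be the largest dimension of the image in $V\catq G$ of the $\zeta$-eigenspace of an element of $G$. Let $-N$ be the degree of the Hilbert series of $\CC[V]^G$; for most representations of connected semisimple groups, $N=\dim V$. Then $\CC[V]^G$ is a polynomial ring if and only if $\sum_\zeta a(\zeta)=N$. For connected semisimple groups we also give a test involving a single element, an analogue of a Coxeter element. The first criterion comes from a Kobayashi--Ochiai theorem for weighted projective spaces, which we prove for arbitrary normal varieties.
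\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a complex reductive group, not necessarily connected, let $V$ be a finite-dimensional representation of $G$, and let $\pi\colon V\to X=V\catq G$ be the quotient map. One calls $V$ \emph{coregular} if $\CC[V]^G$ is a polynomial ring or, equivalently, if $X$ is smooth. This notion also governs the local structure of $X$: by Luna's slice theorem~\cite{luna}, $X$ is smooth along a Luna stratum exactly when the corresponding slice representation is coregular.

By the theorem of Chevalley and Shephard--Todd, a finite subgroup of $\GL(V)$ is coregular if and only if it is generated by pseudo-reflections. For infinite groups there is a criterion for tori~\cite{wehlau}, and there are classifications for connected simple groups~\cite{kpv,schwarz1,ag} and for irreducible representations of connected semisimple groups~\cite{littelmann}; see~\cite[Section 8]{pv} for a survey. Kuttler and Reichstein~\cite{kr} note the absence of a general criterion in their study of whether the Luna stratification is intrinsic. It leads them to work with multiple representations, whose slices they can show not to be coregular. Schwarz~\cite{schwarz2} later treated almost all representations by a different method. We return to the underlying problem and ask two questions.

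\smallskip
(i) Is there one condition, meaningful for every reductive group, that is equivalent to coregularity?

\smallskip
(ii) Can coregularity be detected by a single, suitably chosen, element of $G$?

\smallskip
Pseudo-reflections will not do. For instance, $\SL_n$ acts on $(\CC^n)^{n+1}$ freely outside a set of codimension two, and yet the quotient is an affine space. We start instead from Springer's work on eigenspaces~\cite{springer}. For $g\in G$ and a root of unity $\zeta$, put
\[ V(g,\zeta)=\{v\in V\mid gv=\zeta v\},\qquad
a(\zeta)=\max_{g\in G}\,\dim\pi\bigl(V(g,\zeta)\bigr). \]
Only finitely many $a(\zeta)$ are non-zero. Let $H(t)$ be the Hilbert series of $\CC[V]^G$, viewed as a rational function, and put $N=-\deg H(t)$.

If $\CC[V]^G$ is freely generated by invariants of degrees $d_1,\dots,d_d$, then $a(\zeta)$ is the number of $i$ with $\zeta^{d_i}=1$; for reflection groups this is Springer's theorem. Hence $\sum_\zeta a(\zeta)=\sum_i d_i=N$. Our main result is that this one identity is also sufficient.

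\begin{thm}\label{thm1}
For every representation $V$ of a reductive group $G$ we have
\[ \sum_\zeta a(\zeta)\ \ge\ N, \]
where $\zeta$ runs over all roots of unity. Equality holds if and only if $V$ is coregular.
\end{thm}

The inequality is not new. Its left hand side is the degree of Derksen's universal denominator~\cite{derksen} of $H(t)$. The content of the theorem is the case of equality. In the two most familiar situations the Hilbert series can be removed from the statement.

\begin{cor}\label{cor1}
{\rm(a)} Suppose that $G$ is connected and semisimple, and that the vectors with infinite stabilizer form a set of codimension $\ge 2$. Then $\sum_\zeta a(\zeta)\ge\dim V$, with equality if and only if $V$ is coregular.

\smallskip
{\rm(b)} Suppose that $G\subset\GL(V)$ is finite and contains exactly $r$ pseudo-reflections. Then
\[ \sum_\zeta\ \max_{g\in G}\,\dim V(g,\zeta)\ \ge\ \dim V+r, \]
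with equality if and only if $G$ is generated by pseudo-reflections.
\end{cor}

We now come to question (ii). Assume that $X$ is not a point, and let $h$ be the largest order of a root of unity $\zeta$ such that $gv=\zeta v$ for some $g\in G$ and some $v$ outside the null cone. For an irreducible Weyl group, $h$ is the Coxeter number and $g$ can be taken to be a Coxeter element. In general, multiplication by $\zeta$ descends to an automorphism of $X$ fixing $p=\pi(v)$. If $X$ is singular at $p$, then of course $V$ is not coregular. Otherwise the following theorem applies.

\begin{thm}\label{thm2}
Let $G$ be connected and semisimple, let $h,\zeta,p$ be as above, and suppose that $X$ is smooth at $p$. Write the eigenvalues of $\zeta$ on $T_pX$ as $\zeta^{d_1},\dots,\zeta^{d_d}$, where $1\le d_i\le h$. Then
\[ d_1+\dots+d_d\ \ge\ N. \]
Equality holds if and only if $V$ is coregular, and in that case the $d_i$ are the degrees of the basic invariants.
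\end{thm}

When the principal stabilizer is finite and $p$ is in the principal stratum, this is a closed formula in the weights of $V$; see Corollary~\ref{cor.weights}.

Theorem~\ref{thm1} is deduced from a statement in which no group $G$ appears. Let $R=\bigoplus_{n\ge0}R_n$ be a finitely generated graded algebra with $R_0=\CC$. Then $\GG_m$ acts on $X=\Spec R$, and we write $X^\zeta$ for the fixed locus of a root of unity $\zeta$.

\begin{thm}\label{thm3}
Suppose that $R$ is a normal domain of dimension $d$, and that the smooth locus of $X$ carries a nowhere vanishing $d$-form which is homogeneous of degree $N$. Then
\[ N\ \le\ \sum_\zeta\dim X^\zeta, \]
with equality if and only if $R$ is a polynomial ring.
\end{thm}

If $R$ is generated in degree one, the right hand side is $d$, and we recover the Kobayashi--Ochiai characterization of projective space~\cite{ko}. In general we obtain a characterization of weighted projective spaces (Corollary~\ref{cor.ko}). The lack of such a theorem was recently remarked upon in~\cite{gs}. The closest work known to us is that of Li and Zhou~\cite{lz}. They use orbifold rational curves to bound minimal log discrepancies of isolated Fano cones, characterize orbifolds with ample tangent bundle, and conjecture a characterization of weighted projective spaces by degrees of such curves.

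Our proof also goes through rational curves. It uses Mori's reduction to positive characteristic~\cite{mori} and a construction of Bogomolov and McQuillan~\cite{bm}. The last step, in which a vector field of negative degree splits off a variable, goes back to Mori--Sumihiro~\cite{ms} and Wahl~\cite{wahl}. The new point is that $\sum\dim X^\zeta$ bounds the growth of the spaces of curves on $X$, while $N$ is their expected growth. When the two agree, $X$ is forced to contain very many curves of the least possible degree.

Our criteria are numerical. They decide each given case but do not produce a list of the coregular representations, and Corollary~\ref{cor1}(b) uses the classical theorem rather than reproving it.

\section{Curves on cones}\label{sect.curves}

In Sections~\ref{ss.cones}--\ref{ss.bubble} the base field $K$ is algebraically closed, of any characteristic.

\subsection{Cones}\label{ss.cones}
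A \emph{cone} is a scheme $X=\Spec R$, where $R=\bigoplus_{n\ge0}R_n$ is finitely generated and $R_0=K$. The group $\GG_m$ acts by $f(t\cdot x)=t^nf(x)$ for $f\in R_n$, and the vertex is denoted by $0$. The \emph{zero fiber} of an equivariant morphism of cones is the preimage of $0$. Since it is never empty, we have the first of the following standard facts. The second is the graded Nakayama lemma.

\begin{lem}\label{lem.cone}
Let $\psi\colon Y\to Y'$ be an equivariant morphism of cones.

\smallskip
{\rm(a)} If $Y$ is irreducible, then the zero fiber is non-empty and each of its components has dimension $\ge\dim Y-\dim\psi(Y)$.

\smallskip
{\rm(b)} If the zero fiber is the single point $0$, then $\psi$ is finite. \qed
\end{lem}

Let $X$ be a cone of dimension $d>0$. For $m\ge1$, let $X^{[m]}$ be the zero set of all $R_n$ with $m\nmid n$. Over $\CC$ this is $X^\zeta$, for any $\zeta$ of order $m$. Put
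\[ b=b(X)=\sum_{m\ge 1}\varphi(m)\dim X^{[m]},\qquad
h=h(X)=\max\{m\mid X^{[m]}\ne\{0\}\}, \]
where $\varphi$ is Euler's function. For $\rho\in\QQ$ with denominator $m$, put $a_\rho=\dim X^{[m]}$, and let
\[ \Sigma=\{\rho\in\QQ\mid a_\rho>0\}. \]
This is a discrete set, stable under $\rho\mapsto-\rho$ and $\rho\mapsto\rho+1$. We write $\rho^-$ for the predecessor of $\rho$ in $\Sigma$. Note that
\begin{equation}\label{e.period}
a_0=d,\qquad \sum_{0<\rho\le1}a_\rho=b,\qquad (1/h)^-=0,\qquad 0^-=-1/h.
\end{equation}

\subsection{Spaces of curves}
Let $C$ be a smooth connected projective curve. For $0\neq\gamma\in X(K(C))$ and $c\in C$, set
\[ \ord_c\gamma=\min\{\ord_c f(\gamma)/n\mid f\in R_n,\ n>0\}\in\QQ. \]
The minimum is attained on any set of homogeneous generators $f_i\in R_{n_i}$. For a $\QQ$-divisor $D=\sum D_c\,c$ on $C$, let $\Lambda(D)$ be the space of those $\gamma$ with $\ord_c\gamma\ge-D_c$ for all $c$, together with $\gamma=0$. It is the closed subscheme of $\prod_iH^0(C,\lfloor n_iD\rfloor)$ cut out by the relations among the $f_i$, and it is again a cone. These are affine versions of Drinfeld's spaces of quasi-maps.

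Fix a uniformizer $s$ at $c$. For $\gamma\in\Lambda(D)$, send $f\in R_n$ to the coefficient of $s^{-nD_c}$ in $f(\gamma)$, understood to be $0$ if $nD_c\notin\ZZ$. This is a ring homomorphism $R\to K$. It defines an equivariant \emph{leading term} map
\[ \lt_c\colon\Lambda(D)\to X^{[m]}, \]
where $m$ is the denominator of $D_c$. We have $\lt_c\gamma\ne0$ if and only if $\ord_c\gamma=-D_c$. In particular, $\ord_c\gamma$ always lies in $\Sigma$. When $D$ is integral, we call $\lt_c\gamma\in X$ the \emph{value} of $\gamma\in\Lambda(D)$ at $c$.

\begin{lem}\label{lem.basic}
Let $D$ be an integral divisor on $C$.

\smallskip
{\rm(a)} For $\rho\in\Sigma$, the zero fiber of $\lt_c$ on $\Lambda(D+\rho c)$ is, as a set, $\Lambda(D+\rho^-c)$. Hence
\[ \dim\Lambda(D+\rho c)\le\dim\Lambda(D+\rho^-c)+a_\rho . \]

{\rm(b)} If $c_1,\dots,c_n\in C$ are distinct and $n>h\deg D$, then the map $\Lambda(D)\to X^n$ given by the values at $c_1,\dots,c_n$ is finite.
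\end{lem}

\begin{proof}
(a) The first assertion holds because $\ord_c\gamma\in\Sigma$. For the second, apply Lemma~\ref{lem.cone}(a) to each component.

(b) By (a) and~\eqref{e.period}, the zero fiber lies in $\Lambda(D-\frac1h\sum c_i)$. This divisor has negative degree, so the zero fiber is $\{0\}$.
\end{proof}

\subsection{Minimal curves}\label{ss.bubble}
Take $C=\PP^1$ with coordinate $y$, and let $M=\Lambda(\frac1h\infty)$. Its points are the morphisms $\beta\colon\bbA^1\to X$ with $\deg f(\beta(y))\le n/h$ for all $f\in R_n$. We write $\lt\beta\in X^{[h]}$ for the leading term at $\infty$, with respect to $1/y$. By Lemma~\ref{lem.basic}(a), $\lt\beta=0$ if and only if $\beta$ is constant. Hence, by Lemma~\ref{lem.cone}(b), the morphism
\begin{equation}\label{e.M}
M\to X\times X^{[h]},\qquad\beta\mapsto(\beta(0),\lt\beta)
\end{equation}
is finite.

\begin{defn}
Let $0\ne p\in X^{[h]}$. We say that $X$ is \emph{swept out from $p$} if the image of~\eqref{e.M} contains $X\times\{p\}$.
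\end{defn}

The next lemma is the form of bend-and-break that we need.

\begin{lem}\label{lem.bubble}
Let $D$ be an integral divisor on $C$, let $c\in C$ and let $0\ne p\in X^{[h]}$. Let $\cC\subset\Lambda(D+\frac1hc)$ be an irreducible closed subcone with $\lt_c(\cC)=\GG_m\cdot p\cup\{0\}$. If the values at $c$ of the elements of $\cC\cap\Lambda(D)$ are dense in $X$, then $X$ is swept out from $p$.
\end{lem}

\begin{proof}
Let $\gamma_0\in\cC\cap\Lambda(D)$ have value $x$ at $c$. As the image of~\eqref{e.M} is closed, it suffices to show that it contains $(x,p)$.

Choose a $K[[\tau]]$-point $\gamma_\tau$ of $\cC$ that specializes to $\gamma_0$ and has $\lt_c\gamma_\tau\ne0$. For $f\in R_n$, expand
\[ s^{nD_c}f(\gamma_\tau)=\sum_{j\ge-n/h}f_j(\tau)s^j,\qquad f_j\in K[[\tau]]. \]
Then $f_0(0)=f(x)$, and $f_j(0)=0$ for $j<0$. Let $\alpha$ be the minimum of $\ord_\tau(f_j)/|j|$, taken over $j<0$ and over a finite set of homogeneous generators $f$. It is positive, and it is finite because $\lt_c\gamma_\tau\neq0$. After extracting a root of $\tau$, we may assume that $\alpha$ is an integer divisible by $h$.

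Substitute $s=\tau^\alpha/y$. The resulting series $\sum_jf_j(\tau)\tau^{\alpha j}y^{-j}$ has coefficients in $K[[\tau]]$ when $f$ is a generator, and hence for all $f$. Now set $\tau=0$. The terms with $j>0$ disappear, and we obtain a point $\beta\in M$ with $\beta(0)=x$. By the choice of $\alpha$ it is not constant, so $\lt\beta\ne0$. Also, $\lt\beta$ is the specialization of $\tau^{-\alpha/h}\cdot\lt_c\gamma_\tau$, so it lies in the closure of $\GG_m\cdot p$. Thus $\lt\beta=t\cdot p$ for some $t\in K^*$, and the curve $\beta(t^{-h}y)$ maps to $(x,p)$.
\end{proof}

\subsection{Pulling back bundles}\label{ss.bundles}
From now on $X$ is a complex cone. Let $D$ be integral and put $L=\cO_C(D)$. Twisting $X$ by the $\GG_m$-torsor of $L$ gives a fiber bundle $X_L\to C$, whose scheme of sections is $\Lambda(D)$.

Suppose that all values of $\gamma\in\Lambda(D)$ lie in a $\GG_m$-stable open set $U\subset X_{\sm}$. An equivariant vector bundle $\cE$ on $U$ then gives a vector bundle $\gamma^*\cE$ on $C$. A homogeneous section of $\cE$ of degree $n$ gives a section of $\gamma^*\cE\otimes L^n$. Here forms are graded so that $\deg df=\deg f$, and a vector field has degree $n$ if it raises degrees by $n$.

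Write $T$ for the tangent bundle. A vector field of degree $-h$ gives a map $L^h\to\gamma^*T$. A nowhere vanishing $d$-form of degree $N$ gives
\begin{equation}\label{e.degree}
\deg\gamma^*T=N\deg D .
\end{equation}

\begin{lem}\label{lem.test}
Let $Y$ be a normal irreducible cone of dimension $\ge2$. Let $Y_2\subset Y$ be a closed subcone of codimension $\ge2$, let $Y_1\subset Y$ be a closed subcone of codimension $1$, and let $Y_0\subset Y$ be a dense open $\GG_m$-stable subset. Then there are a curve $C$, an integral divisor $D$ of positive degree, and an element $\gamma$ of the space $\Lambda(D)$ formed for $Y$, such that no value of $\gamma$ lies in $Y_2$, some value lies in $Y_1$, and some value lies in $Y_0$.
\end{lem}

\begin{proof}
Let $C_0$ be a general complete intersection curve in the projective variety $(Y\setminus\{0\})/\GG_m$. It misses the image of $Y_2$ and meets the images of $Y_1$ and $Y_0$. Lift its generic point to some $\gamma\in Y(\CC(C))$, where $C\to C_0$ is a finite cover. After passing to a further ramified cover, all $\ord_c\gamma$ are integers. Put $D=-\sum(\ord_c\gamma)c$. The value of $\gamma$ at $c$ is then non-zero and lies over the image of $c$ in $C_0$. Sections of a multiple of $D$ define the non-constant map $C\to C_0$, so $\deg D>0$.
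\end{proof}

\subsection{Reduction to positive characteristic}\label{ss.mori}
We recall Mori's method~\cite{mori}. Let $C$ have genus $g$, and let $W\to C$ be a quasi-projective morphism which is smooth of relative dimension $r$ along a section $\sigma$. Put $E=\sigma^*T_{W/C}$. Over any algebraically closed field, the scheme of sections of $W$ has dimension at least $\chi(E)=\deg E+r(1-g)$ at $\sigma$; see~\cite[Section I.2]{kollar}.

Suppose that these data, and a cone $X$, are given over $\CC$. They are defined over a finitely generated subring of $\CC$. A \emph{general reduction} is the geometric fiber over a closed point in a sufficiently small dense open subset of the spectrum of that ring. It has positive characteristic. It preserves irreducibility, finiteness of morphisms, smoothness along $\sigma$, the numbers $g$ and $\deg E$, and the dimensions of any finitely many given schemes. In particular, it preserves $\dim M$ and all $\dim X^{[m]}$, and hence $b$ and $h$.

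In a general reduction we may pull $W$ back along an iterated Frobenius morphism $C'\to C$ of arbitrarily large degree $q$. The curve $C'$ still has genus $g$, so the scheme of sections of $W\times_CC'$ has dimension at least
\begin{equation}\label{e.mori}
q\deg E+r(1-g).
\end{equation}

\section{Proof of Theorem~\ref{thm3}: the two main steps}

The proof consists of the following two propositions, which are established in the next two sections.

\begin{prop}\label{prop.sweep}
Let $X$ be as in Theorem~\ref{thm3}, with $d\ge2$. Then $N\le b$. If $N=b$, then $X$ is swept out from some point $p$.
\end{prop}

\begin{prop}\label{prop.split}
Let $X=\Spec R$ be a normal irreducible complex cone which is swept out from $p$. Then $R=R'[u]$, where $R'$ is a graded subalgebra and $u$ is a variable of degree $h$. In the corresponding decomposition $X=X'\times\bbA^1$ we have $p=(0,1)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm3}]
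The sum in the theorem is $b$. If $R$ is a polynomial ring, it has homogeneous free generators, of degrees $d_i$ say, and $N=\sum d_i=b$. This covers the case $d\le1$, since $R$ is normal.

Let $d\ge2$. The inequality is part of Proposition~\ref{prop.sweep}. If $N=b$, the two propositions give $X=X'\times\bbA^1$, where the coordinate $u$ on $\bbA^1$ has degree $h$. The cone $X'$ is normal, and
\[ b(X')=b-\sum_{m\mid h}\varphi(m)=b-h. \]
Contracting the given form with $\partial/\partial u$ and restricting to $u=0$, we get a nowhere vanishing $(d-1)$-form of degree $N-h$ on $X'_{\sm}$. By induction on $d$, the ring $R'$ is polynomial, and so is $R$.
\end{proof}

\begin{cor}\label{cor.ko}
Let $P$ be a normal projective variety of positive dimension, and let $A$ be an ample $\QQ$-Cartier Weil divisor with $K_P\sim-NA$. Let $P_m$ be the set of points at which the Cartier index of $A$ is divisible by $m$, and put $\dim\emptyset=-1$. Then
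\[ N\le\sum_{m\ge1}\varphi(m)(1+\dim P_m). \]
Equality holds if and only if $P$ is a well-formed weighted projective space and $\cO(A)=\cO(1)$.
\end{cor}

\begin{proof}
The ring $R=\bigoplus_nH^0(P,nA)$ is normal. Over $P_{\sm}$, the map $X\setminus\{0\}\to P$ is the $\GG_m$-torsor of $A$, and the rest of $X$ has codimension $\ge2$. So $K_P\sim-NA$ provides the form required in Theorem~\ref{thm3}. The stabilizer in $\GG_m$ of a non-zero point of $X$ has order equal to the Cartier index of $A$ at its image. Hence $\dim X^{[m]}=1+\dim P_m$.
\end{proof}

\section{Proof of Proposition~\ref{prop.sweep}}

By Lemma~\ref{lem.test}, there are a curve of some genus $g$, a divisor $D_0$ of positive degree on it, and an element of $\Lambda(D_0)$ with all values in $X_{\sm}$. Pass to a general reduction and pull back by Frobenius. By~\eqref{e.degree} and~\eqref{e.mori}, we obtain a curve $C$ of genus $g$ and an integral divisor $D_1$, of arbitrarily large degree $n$, such that
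\[ \dim\Lambda(D_1)\ge nN+d(1-g). \]

Fix $c\in C$. For $\rho\in\Sigma\cap[-n,0]$ put
\[ \epsilon(\rho)=\dim\Lambda(D_1+\rho^-c)+a_\rho-\dim\Lambda(D_1+\rho c). \]
These are non-negative integers, by Lemma~\ref{lem.basic}(a). Their sum telescopes. The divisor $D_1+(-n)^-c$ has negative degree, so~\eqref{e.period} gives
\[ 0\le\sum_\rho\epsilon(\rho)=nb+d-\dim\Lambda(D_1)\le n(b-N)+dg. \]
Since $n$ is arbitrarily large, $N\le b$.

Now suppose that $N=b$. Then at most $dg$ of the numbers $\epsilon(\rho)$ are non-zero. So for $n$ large there is an integer $j\in[-n,-1]$ with $\epsilon(j)=\epsilon(j+1/h)=0$. For $D=D_1+jc$ this says that
\begin{align}
\dim\Lambda(D+\tfrac1hc)&=\dim\Lambda(D)+\dim X^{[h]},\label{e.up}\\
\dim\Lambda(D)&=\dim\Lambda(D-\tfrac1hc)+d.\label{e.down}
\end{align}

Let $\cC_1$ be a component of $\Lambda(D+\frac1hc)$ of maximal dimension. By~\eqref{e.up} and Lemma~\ref{lem.cone}(a), the set $\lt_c(\cC_1)$ has the same dimension as $X^{[h]}$. Let $p$ be any non-zero point of it. Every component of the fiber of $\cC_1$ over $p$ has dimension $\ge\dim\Lambda(D)$. Choose one, and let $\cC$ be the closure of the union of its $\GG_m$-translates. Then $\cC$ is an irreducible cone with
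\[ \dim\cC\ge\dim\Lambda(D)+1,\qquad \lt_c(\cC)=\GG_m\cdot p\cup\{0\}. \]

By Lemma~\ref{lem.cone}(a), any component $\cC'$ of the zero fiber $\cC\cap\Lambda(D)$ has dimension $\dim\Lambda(D)$. Consider the map $\cC'\to X$ given by the value at $c$. Its zero fiber lies in $\Lambda(D-\frac1hc)$. By~\eqref{e.down} and Lemma~\ref{lem.cone}(a), this map is dominant. Lemma~\ref{lem.bubble} now shows that $X$ is swept out from $p$.

Letting $p$ vary, we find that $\dim M\ge d+\dim X^{[h]}$. This holds in a general reduction, and hence over $\CC$. The morphism~\eqref{e.M} is finite, so its image contains a component of $X\times X^{[h]}$ of maximal dimension. The proposition follows.
\qed

\section{Proof of Proposition~\ref{prop.split}}

Through a point of $X$ there pass finitely many minimal curves with leading term $p$. Their velocities form a multivalued vector field of degree $-h$. We will show that it is in fact single valued.

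\subsection{A bound for foliations}

\begin{lem}\label{lem.slope}
Let $U\subset X_{\sm}$ be open and $\GG_m$-stable, and let $\cF\subset T_U$ be an equivariant involutive subbundle of rank $r$. Let $D$ be an integral divisor of positive degree, and let $\gamma\in\Lambda(D)$ have all its values in $U$. If $\gamma^*\cF$ is ample, then
\[ \deg\gamma^*\cF\le rh\deg D. \]
\end{lem}

\begin{proof}
We use the construction of~\cite{bm}. The bundle $\cF$ defines a regular foliation on $U_L\subset X_L$, tangent to the fibers over $C$. The local leaves through the points of the section $\gamma(C)$ form a germ $W_0$ of a complex manifold of dimension $r+1$. The normal bundle of $\gamma(C)$ in $W_0$ is $\gamma^*\cF$.

A smooth germ along a projective curve with ample normal bundle has the same dimension as its Zariski closure; see~\cite[Theorem 6.7]{hartshorne}, \cite[Theorem 3.5]{bost} or~\cite{bm}. So at each of its points, $W_0$ is an analytic branch of its Zariski closure in $X_L$. Let $W$ be the normalization of that closure. Then $W_0$ lifts to an open subset of $W$. Thus $W\to X_L$ is finite, $W$ is irreducible of dimension $r+1$, and $\gamma$ lifts to a section along which $W\to C$ is smooth, with relative tangent bundle $\gamma^*\cF$.

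Pass to a general reduction, and pull back along a Frobenius morphism $C'\to C$ of degree $q$. Let $D'$ be the pull-back of $D$, and let $S$ be the scheme of sections of $W\times_CC'$. The map $S\to\Lambda(D')$ has finite fibers. Compose it with the values at $n=qh\deg D+1$ distinct points. By Lemma~\ref{lem.basic}(b), the resulting map $S\to X^n$ has finite fibers as well. It factors through a product of $n$ fibers of $W\to C$, each of dimension $r$. Together with~\eqref{e.mori}, this gives
\[ q\deg\gamma^*\cF+r(1-g)\le\dim S\le r(qh\deg D+1). \]
Divide by $q$ and let $q\to\infty$.
\end{proof}

\subsection{Multivalued vector fields}

\begin{lem}\label{lem.slice}
Let $\Spec B$ be a reduced complex cone with $h(\Spec B)\le h$, and let $\xi\ne0$ be a derivation of $B$ of degree $-h$. Then $\xi$ is locally nilpotent, and $\xi u=1$ for some $u\in B_h$.
\end{lem}

\begin{proof}
Local nilpotence is clear, since $\xi$ lowers degrees. Choose a point $z$ where $\xi$ does not vanish. The curve $\beta(y)=\exp(y\xi)z$ is not constant, and $f(\beta(y))=\sum_j(\xi^jf)(z)y^j/j!$ has degree $\le n/h$ for $f\in B_n$. So $-1/h\le\ord_\infty\beta<0$. The denominator of $\ord_\infty\beta$ is at most $h$, whence $\ord_\infty\beta=-1/h$. This means that $\xi^jf$ is a non-zero constant for some $j\ge1$ and some $f\in B_{jh}$. Take for $u$ a suitable multiple of $\xi^{j-1}f$.
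\end{proof}

\begin{prop}\label{prop.single}
Let $X=\Spec R$ be a normal irreducible complex cone of dimension $\ge2$, and let $h=h(X)$. Let $R\subset A$ be a finite extension of graded domains, and let $\partial\colon R\to A$ be a derivation of degree $-h$. Then $\partial(R)\subset R$.
\end{prop}

\begin{proof}
We may assume that $\partial\neq0$. Let $\nu\colon Y=\Spec B\to X$ be the normalization of $X$ in a Galois closure of the fraction field of $A$, and let $\Gamma$ be the Galois group. The variety $Y$ is the normalization of a component of a fiber power of $\Spec A$ over $X$. Hence $\GG_m$ acts on $Y$, making it a cone. Since $\GG_m$ is connected, this action commutes with $\Gamma$.

The derivations $g\circ\partial\colon R\to B$, for $g\in\Gamma$, are sections of $\nu^*T$ of degree $-h$. Let $E$ be their span over $\CC$. We must show that $\Gamma$ acts trivially on $E$.

\smallskip
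{\bf Step 1.} The subspace spanned by $E$ in the generic fiber of $\nu^*T$ is $\Gamma$-stable. So it descends to a saturated, $\GG_m$-equivariant subsheaf $\cF_1\subset T$ on $X_{\sm}$. Put $\cF_0=0$, and let $\cF_{i+1}$ be the saturation of $\cF_i+[\cF_1,\cF_i]$ for $i\geq 1$. This chain stabilizes at an involutive subsheaf $\cF$.

Choose a $\GG_m$-stable open set $U\subset X_{\sm}$, whose complement in $X$ has codimension $\ge2$, on which all the $\cF_i$ are subbundles. On $U$ the bracket induces equivariant, $\cO_U$-linear, generically surjective maps
\begin{equation}\label{e.bracket}
\cF_1\otimes(\cF_i/\cF_{i-1})\to\cF_{i+1}/\cF_i .
\end{equation}

Choose $\xi_1,\dots,\xi_k\in E$ which form a basis of the generic fiber of $\nu^*\cF_1$. We claim that they form a basis at every point of $\nu^{-1}(U)$.

If not, the section $\omega=\xi_1\wedge\dots\wedge\xi_k$ of $\nu^*\det\cF_1$ vanishes along a $\GG_m$-stable hypersurface. By Lemma~\ref{lem.test}, there is a curve on $Y$ with all values in $\nu^{-1}(U)$, with one value on this hypersurface, and with one value at which $\omega\ne0$ and the maps~\eqref{e.bracket} are surjective. Let $\gamma\in\Lambda(D)$ be its image on $X$. Put $L=\cO_C(D)$ and $\cE_i=\gamma^*(\cF_i/\cF_{i-1})$.

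The $\xi_j$ give an injective map $(L^h)^{\oplus k}\to\cE_1$ between bundles of rank $k$, and this map is not an isomorphism. By~\eqref{e.bracket}, each $\cE_i$ receives a generically surjective map from a direct sum of copies of $L^{ih}$. It follows that each non-zero $\cE_i$ is ample, and that
\[ \deg\cE_i\ge ih\deg D\cdot\op{rank}\cE_i, \]
with strict inequality for $i=1$. Thus $\gamma^*\cF$ is ample, of degree $>h\deg D\cdot\op{rank}\cF$. This contradicts Lemma~\ref{lem.slope} and proves the claim.

Every element of $E$ is therefore a combination of the $\xi_j$ whose coefficients are regular functions of degree $0$ on $\nu^{-1}(U)$. As $Y$ is normal, these functions lie in $B_0=\CC$. So $\xi_1,\dots,\xi_k$ is a basis of $E$, and a non-zero element of $E$ vanishes nowhere on $\nu^{-1}(U)$.

\smallskip
{\bf Step 2.} Let $\Gamma_0$ be the kernel of the action of $\Gamma$ on $E$. If $g\in\Gamma$ fixes a point of $\nu^{-1}(U)$, then $g\xi-\xi$ vanishes at that point for every $\xi\in E$. By Step 1, $g\in\Gamma_0$. Hence $Y'=Y/\Gamma_0\to X$ is \'etale over $U$.

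The elements of $E$ take values in $B'=B^{\Gamma_0}$. They are thus vector fields on the preimage of $U$ in $Y'$, and by normality they extend to derivations of $B'$ of degree $-h$. The action of $\Gamma$ on $E$ becomes conjugation of derivations. Since $Y'\to X$ is finite and equivariant, $h(Y')\le h$.

Suppose that some $g\in\Gamma$ has an eigenvector $\xi\in E$ with eigenvalue $\varepsilon\ne1$. Let $\beta(y)=\exp(y\xi)0$ be the orbit of the vertex of $Y'$. By Lemma~\ref{lem.slice}, $\beta(1)\ne0$. Both $\GG_m$ and $\Gamma$ fix the vertex, so
\[ t\cdot\beta(y)=\beta(t^hy),\qquad g\beta(y)=\beta(\varepsilon^{\pm1}y). \]
Consequently the image of $\beta(1)$ in $X$ is a non-zero point fixed by every $t$ such that $t^h$ is a power of $\varepsilon$. These $t$ form a cyclic group of order $>h$, contrary to the definition of $h$. Hence $\Gamma=\Gamma_0$, and $\partial(R)\subset B^\Gamma=R$.
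\end{proof}

\subsection{Conclusion of the proof}
Proposition~\ref{prop.split} is clear if $\dim X=1$, so assume that $\dim X\ge2$. Let $M_p=\{\beta\in M\mid\lt\beta=p\}$. By assumption, the finite map $M_p\to X$, $\beta\mapsto\beta(0)$, is surjective. Let $\Spec A$ be a reduced irreducible component of $M_p$ which maps onto $X$.

The group $\GG_m$ acts on $M_p$ by $\beta(y)\mapsto t\cdot\beta(t^{-h}y)$, and $\GG_a$ acts by translating $y$. Both groups preserve $\Spec A$. The first action makes $R\subset A$ a finite extension of graded domains. The second is generated by a derivation $\partial$ of $A$ of degree $-h$, and
\begin{equation}\label{e.taylor}
f(\beta(y))=\sum_j(\partial^jf)(\beta)\,y^j/j!\qquad(f\in R,\ \beta\in\Spec A).
\end{equation}
The curves $\beta$ are not constant, so $\partial(R)\ne0$. By Proposition~\ref{prop.single}, $\partial(R)\subset R$. By Lemma~\ref{lem.slice}, $\partial u=1$ for some $u\in R_h$. As $\partial$ is locally nilpotent, it follows that $R=R'[u]$, where $R'=R\cap\op{Ker}\partial$.

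Finally, \eqref{e.taylor} shows that elements of $R'$ are constant along $\beta$, and that $u(\beta(y))=u(\beta(0))+y$. So $p=\lt\beta=(0,1)$.
\qed

\section{Proof of Theorem~\ref{thm1}}

We return to $X=V\catq G$ and $R=\CC[V]^G$. This ring is normal, and it is Cohen--Macaulay by the theorem of Hochster and Roberts~\cite{hr}. Its canonical module, the module of $d$-forms on $X_{\sm}$, has Hilbert series $(-1)^dH(1/t)$. Thus $N$ is the least degree of a non-zero $d$-form on $X_{\sm}$.

\subsection{Preliminaries}

\begin{lem}\label{lem.eigen}
For every root of unity $\zeta$ we have $a(\zeta)=\dim X^\zeta$.
\end{lem}

\begin{proof}
Clearly $\pi(V(g,\zeta))\subset X^\zeta$. Conversely, let $x\in X^\zeta$, and let $v\in\pi^{-1}(x)$ have a closed orbit. Then $\zeta v$ lies in the same fiber and also has a closed orbit, so $\zeta v=gv$ for some $g\in G$. The set of such $g$ is a union of components of the algebraic group $\{g\mid gv\in\langle\zeta\rangle v\}$. It therefore contains an element of finite order.

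The elements of finite order in $G$ form countably many conjugacy classes, and $\pi(V(g,\zeta))$ depends only on the class of $g$. So $X^\zeta$ is a countable union of constructible sets of this form, and one of them has dimension $\dim X^\zeta$.
\end{proof}

The next lemma is contained in~\cite{derksen}. We include the short proof.

\begin{lem}\label{lem.denominator}
Let $Q(t)=\prod_\zeta(1-\zeta t)^{a(\zeta)}$. Then $Q(t)H(t)$ is a polynomial.
\end{lem}

\begin{proof}
The poles of $H$ are roots of unity. Let $\zeta$ have order $m$. Among a set of homogeneous generators of $R$, let $f_1,\dots,f_k$ be those whose degrees are not divisible by $m$. Then $H(t)\prod_i(1-t^{\deg f_i})$ is the alternating sum of the Hilbert series of the Koszul homology modules of $f_1,\dots,f_k$. These modules are finitely generated and supported on $X^\zeta$. Hence $H$ has a pole of order at most $\dim X^\zeta$ at $\zeta^{-1}$.
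\end{proof}

\subsection{Proof of the theorem and of Corollary~\ref{cor1}}
The polynomial $QH$ has degree $\sum_\zeta a(\zeta)-N$. This proves the inequality. If $V$ is coregular, then equality holds, by Lemma~\ref{lem.eigen} and the computation in the introduction.

Conversely, suppose that equality holds. Then $H=1/Q$. The polynomial $Q$ is $(1-t)^d$ times a product of cyclotomic polynomials $\Phi_m$ with $m\ge2$, and these are palindromic. So $H(1/t)=(-1)^dt^NH(t)$. The canonical module therefore has Hilbert series $t^NH(t)$. As in~\cite[Theorem 4.4]{stanley}, a non-zero form of degree $N$ generates a submodule with the same Hilbert series, and hence generates the whole module. This form vanishes nowhere on $X_{\sm}$. By Lemma~\ref{lem.eigen} and Theorem~\ref{thm3}, $R$ is a polynomial ring. Theorem~\ref{thm1} is proved.

Under the hypotheses of Corollary~\ref{cor1}(a), we have $N=\dim V$ by a theorem of Knop~\cite{knop}; see also~\cite{kl}. This proves part (a).

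In part (b), the canonical module consists of the $G$-invariant top forms on $V$. If the pointwise stabilizer of a hyperplane has order $e$, then every such form vanishes to order at least $e-1$ along that hyperplane. These numbers $e-1$ add up to $r$, so
\[ \sum_\zeta a(\zeta)\ge N\ge\dim V+r. \]
Also $a(\zeta)=\max_g\dim V(g,\zeta)$, since $\pi$ is finite. If the outer terms are equal, then $V$ is coregular by Theorem~\ref{thm1}, so $G$ is generated by pseudo-reflections. Conversely, for a reflection group with degrees $d_i$, both outer terms equal $\sum d_i$.
\qed

\subsection{Luna strata and examples}
Define the \emph{defect} of a representation by
\[ \delta(G,V)=\sum_\zeta a(\zeta)-N\ge0. \]
Combining Theorem~\ref{thm1} with the slice theorem, we obtain the singular locus of every quotient.

\begin{cor}\label{cor.luna}
Let $v\in V$ have a closed orbit, with stabilizer $G_v$ and slice representation $S_v$. Then $X$ is singular at $\pi(v)$ if and only if $\delta(G_v,S_v)>0$. \qed
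\end{cor}

\begin{remark}
Consider a family of representations that is closed under passing from $(G,V)$ to $(N_G(G_v),V^{G_v})$, for $v$ with closed orbit. Kuttler and Reichstein~\cite[Section 4]{kr} call it \emph{acceptable} if, in addition, the smooth locus of each quotient is its principal stratum. They prove that the Luna stratification is then intrinsic for every member. By Corollary~\ref{cor.luna}, such a family is acceptable if and only if every non-principal slice of every member has positive defect.
\end{remark}

\begin{example}
Let $G=\SL_n$ and $V=(\CC^n)^k$, where $k>n\ge2$. Here $N=kn$, by Knop's theorem. The space $V(g,\zeta)$ lies in the null cone unless $g$ is the scalar $\zeta$. So $a(\zeta)=kn-n^2+1$ if $\zeta^n=1$, and $a(\zeta)=0$ otherwise. We find $\delta=n(n-1)(k-n-1)$, which vanishes exactly when $k=n+1$.
\end{example}

\begin{example}
Let $G=\op{PGL}_2$ act by conjugation on $k$-tuples of $2\times2$ matrices, where $k\ge2$. Here $N=4k$ and $a(1)=4k-3$. The $(-1)$-eigenspace of $\op{diag}(1,-1)$ consists of the tuples with zero diagonal, so $a(-1)=2k-1$. For any other $\zeta$, the eigenspaces lie in the null cone. Thus $\delta=2k-4$. This accounts for the exceptional case of pairs of $2\times2$ matrices in~\cite{kr}.
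\end{example}

\section{Proof of Theorem~\ref{thm2}}

In this section $G$ is connected and semisimple. Then $R$ is factorial and Cohen--Macaulay, hence Gorenstein. So there is a nowhere vanishing $d$-form $\Omega$ of degree $N$ on $X_{\sm}$. By Boutot's theorem~\cite{boutot}, $X$ has rational singularities, so $\Omega$ extends to a regular form on a resolution $\widetilde X\to X$.

Moreover, $\pi^{-1}(X\setminus X_{\sm})$ has codimension $\ge2$ in $V$. Indeed, a $G$-stable hypersurface is the zero set of an invariant, and so it maps onto a hypersurface in $X$.

We take $C=\PP^1$, with coordinate $y$, and write $\Lambda(\rho)$ for $\Lambda(\rho\cdot\infty)$ and $\lt$ for the leading term at $\infty$.

\subsection{An upper bound}

\begin{lem}\label{lem.upper}
Let $n\ge0$ be an integer, and let $\cC'\subset\Lambda(n)$ be an irreducible closed subvariety whose values at $0$ are dense in $X$. Then $\dim\cC'\le nN+d$. If equality holds, then the values of $\cC'$ at $\infty$ are also dense in $X$.
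\end{lem}

\begin{proof}
Let $S$ be the smooth locus of $\cC'$. Consider the dominant morphisms $\Psi,\Psi'\colon\bbA^1\times S\to X$ given by
\[ \Psi(y,\gamma)=\gamma(y),\qquad\Psi'(s,\gamma)=s^n\cdot\gamma(1/s). \]
They lift to $\widetilde X$ outside sets of codimension two. Hence $\Psi^*\Omega$ and $\Psi'^*\Omega$ are regular.

Fix a general $\gamma\in S$. The tangent space $\Theta=T_\gamma S$ embeds in the generic fiber of $\gamma^*T$, a $d$-dimensional vector space over $\CC(y)$. It spans this fiber, by generic smoothness of $\Psi(0,\cdot)$. For $\theta_1,\dots,\theta_d\in\Theta$, the function $\Omega(\theta_1,\dots,\theta_d)$ of $y$ is a polynomial, because $\Psi^*\Omega$ is regular. Its degree is at most $nN$, because $\Psi'^*\Omega$ is regular.

The coefficient of $y^{nN}$ in this polynomial is given by the restriction of $\Psi'^*\Omega$ to $\{0\}\times S$. If the values at $\infty$ are not dense in $X$, then $\{0\}\times S$ does not dominate $\widetilde X$, and this restriction is zero.

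Let $\cE$ be the $\cO_{\PP^1}$-submodule of the generic fiber generated by $\Theta$. It is a globally generated bundle of rank $d$, so $\dim\Theta\le\deg\cE+d$. We have shown that $\Omega$ embeds $\det\cE$ in $\cO(nN)$, and even in $\cO(nN-1)$ if the values at $\infty$ are not dense. The lemma follows.
\end{proof}

\subsection{A family of curves with leading term $p$}
The integers $d_i$ do not depend on the choice of the primitive $h$-th root $\zeta$, so we take $\zeta=e^{2\pi i/h}$. As in the proof of Lemma~\ref{lem.eigen}, we have $p=\pi(v)$ and $gv=\zeta v$, with $g$ of finite order. Write $g=\exp(2\pi i\lambda)$, where $\lambda$ is a rational cocharacter of a maximal torus. Let $V=\bigoplus_\mu V_\mu$ be the weight decomposition.

Choose an integer $n\geq 0$ with $n\ge\langle\mu,\lambda\rangle$ for all weights $\mu$, and put $\rho=n+1/h$. Let $\mathcal V$ be the space of polynomial maps $w=\sum w_\mu\colon\bbA^1\to V$ such that
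\[ \deg w_\mu\le\rho-\langle\mu,\lambda\rangle\quad\text{for all }\mu. \]
It contains the constant maps. Let $\op{top}(w)$ be the sum of the coefficients of $y^{\rho-\langle\mu,\lambda\rangle}$ in $w_\mu$, taken over those $\mu$ for which this exponent is an integer. Then $\op{top}$ maps $\mathcal V$ onto $V(g,\zeta)$. Every invariant is a sum of monomials of weight zero. Hence
\[ \pi\circ w\in\Lambda(\rho)\quad\text{and}\quad\lt(\pi\circ w)=\pi(\op{top}w). \]
Put $\mathcal V_v=\op{top}^{-1}(v)$ and $\mathcal V_0=\op{top}^{-1}(0)$. Let $\Lambda_p\subset\Lambda(\rho)$ be the fiber of $\lt$ over $p$, and put
\[ \kappa=\frac1h\Bigl(N-\sum_id_i\Bigr). \]

\begin{lem}\label{lem.lower}
The curves $\pi\circ w$, with $w\in\mathcal V_v$, lie in a component of $\Lambda_p$ of dimension at least $nN+d+\kappa$.
\end{lem}

\begin{proof}
Evaluation at any $y\in\CC$ is an affine surjection $\mathcal V_v\to V$, and $\pi^{-1}(X\setminus X_{\sm})$ has codimension $\ge2$. So for general $w\in\mathcal V_v$, the curve $\gamma=\pi\circ w$ maps $\bbA^1$ into $X_{\sm}$, and $\pi$ is smooth at $w(0)$. It suffices to show that $\Lambda_p$ is smooth at $\gamma$, of dimension at least $nN+d+\kappa$.

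Let $\widetilde C\to\PP^1$ be the $\mu_h$-cover $y=\eta^{-h}$, and let $c\in\widetilde C$ be the point $\eta=0$. Let $\widetilde\Lambda_p$ be the scheme of those elements of $\Lambda((nh+1)c)$, formed on $\widetilde C$, whose value at $c$ is $p$. Then $\Lambda_p$ is the fixed locus of $\mu_h$ in $\widetilde\Lambda_p$.

On $\widetilde C$, all values of $\gamma$ lie in $X_{\sm}$, and $\cE=\gamma^*T$ has degree $(nh+1)N$ by~\eqref{e.degree}. Varying $w$ in $\mathcal V_v$ gives sections of $\cE(-c)$ which span the fiber over $y=0$. Since $\widetilde C$ is rational, $H^1(\cE(-c))=0$. So $\widetilde\Lambda_p$ is smooth at $\gamma$, with tangent space $H^0(\cE(-c))$. Hence $\Lambda_p$ is smooth at $\gamma$, with tangent space $H^0(\PP^1,\cE_0)$, where $\cE_0$ is the sheaf of $\mu_h$-invariant sections of $\cE(-c)$.

Away from $c$, the pull-back of $\cE_0$ to $\widetilde C$ is $\cE$. Near $c$, our section is given by $\gamma^\natural(\eta)=\eta^{nh+1}\cdot\gamma(\eta^{-h})$, and invariance means that $\gamma^\natural(\zeta\eta)=\zeta\cdot\gamma^\natural(\eta)$. Choose local coordinates $x_i$ at $p$ with $x_i(\zeta\cdot x)=\zeta^{d_i}x_i(x)$. Since $1\le d_i\le h$, the sections $\eta^{d_i}\partial/\partial x_i$ form a local basis of $\cE_0$. Therefore
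\[ h\deg\cE_0=(nh+1)N-\sum_id_i . \]
By Riemann--Roch, $\dim H^0(\cE_0)\ge nN+d+\kappa$.
\end{proof}

\subsection{Conclusion of the proof}
Let $\cC\subset\Lambda(\rho)$ be the closure of the union of the $\GG_m$-translates of the component in Lemma~\ref{lem.lower}. It has dimension at least $nN+d+\kappa+1$, and $\lt(\cC)=\GG_m\cdot p\cup\{0\}$. It contains $\pi\circ w$ whenever $\op{top}(w)\in\CC^*v$, and hence also for all $w\in\mathcal V_0$.

Let $\cC'$ be a component of the zero fiber $\cC\cap\Lambda(n)$ which contains all $\pi\circ w$ with $w\in\mathcal V_0$. The constant maps lie in $\mathcal V_0$, so the values of $\cC'$ at $0$ fill $X$. By Lemmas~\ref{lem.cone}(a) and~\ref{lem.upper},
\[ nN+d+\kappa\le\dim\cC'\le nN+d. \]
So $\kappa\le0$, which is the inequality of Theorem~\ref{thm2}.

Suppose that $\kappa=0$. Then the values of $\cC'$ at $\infty$ are dense in $X$, by Lemma~\ref{lem.upper}. By Lemma~\ref{lem.bubble}, $X$ is swept out from $p$. By Proposition~\ref{prop.split}, $X=X'\times\bbA^1$ with $p=(0,1)$. Since $X$ is smooth at $p$, the cone $X'$ is smooth at its vertex. Hence $X'$ and $X$ are affine spaces.

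Conversely, suppose that $V$ is coregular. Then $h$ is the largest of the degrees of the basic invariants, and $\zeta$ acts linearly on $X$ with these degrees as exponents. So they are the $d_i$, and their sum is $N$.
\qed

\begin{cor}\label{cor.weights}
Let $G$ and $V$ be as in Corollary~\ref{cor1}(a). Let $g=\exp(2\pi i\lambda)$ and $gv=e^{2\pi i/h}v$, with $v$ outside the null cone, as above. Suppose that the principal stabilizer is finite and that $\pi(v)$ lies in the principal stratum. Then
\[ \sum_\mu\Bigl(\Bigl\lfloor\langle\mu,\lambda\rangle-\frac1h\Bigr\rfloor+1\Bigr)\ \ge\ \frac{\dim G+\dim C_G(g)}2, \]
where $\mu$ runs over the weights of $V$ with multiplicity and $C_G(g)$ is the centralizer of $g$. Equality holds if and only if $V$ is coregular.
\end{cor}

\begin{proof}
By the slice theorem, $X$ is smooth at $p=\pi(v)$ and $T_pX=V/\mathfrak gv$. The action of $\zeta$ on this space is induced by $\zeta g^{-1}$, which acts on $\mathfrak gv\simeq\mathfrak g$ as $\op{Ad}(g^{-1})$.

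For $r\in\QQ$, let $\|r\|=r+\lfloor-r\rfloor+1$ be the representative of $r$ modulo $\ZZ$ in $(0,1]$. Then
\[ \frac1h\sum_id_i=\sum_\mu\bigl\|\tfrac1h-\langle\mu,\lambda\rangle\bigr\|-\sum_\alpha\|-\langle\alpha,\lambda\rangle\|, \]
where $\alpha$ runs over all weights of $\mathfrak g$, with multiplicity. Pairing $\alpha$ with $-\alpha$ shows that the second sum is $(\dim G+\dim C_G(g))/2$. Since $\sum\mu=0$, the first sum is $(\dim V)/h$ plus the left hand side of the asserted inequality. Now apply Theorem~\ref{thm2} with $N=\dim V$.
\end{proof}

\begin{example}
Let $G=\SL_2$ act on binary forms of odd degree $k\ge3$, so that $N=k+1$. An eigenvector of a diagonal matrix which is not in the null cone involves two weights $i>0>-j$. The order of its eigenvalue then divides $(i+j)/\gcd(i,j)$. Hence $h=2k-2$. This value is attained by $v=z_1^k+z_1z_2^{k-1}$, which lies over the principal stratum.

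The exponents on $V/\mathfrak gv$ are $2,4,\dots,2k-2$, with $2k-4$ omitted. Thus $\sum d_i-N=(k-1)(k-3)$. We recover, from one form, the classical fact that among these representations only the cubics are coregular, with a single basic invariant of degree $4$.
\end{example}

\end{document}
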